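# K-stable surfaces without cscK metrics, and counterexamples to the Codogni–Stoppa conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge2$ we construct a K-stable polarised manifold with finite automorphism group and no constant scalar curvature Kähler metric. The same construction disproves the Codogni–Stoppa conjecture on equivariant K-polystability, both for a maximal torus and for a group of order two. It also gives K-polystable manifolds with non-reductive automorphism group, and K-semistable manifolds with infinitely many K-polystable degenerations. Finally, K-stability is neither a numerical property of the polarisation nor an open condition. These results follow from a classification of the test configurations with zero Donaldson–Futaki invariant on certain blown-up projective bundles over an elliptic curve.

## 1. Introduction

We work over $\mathbb C$, with the definitions of [CS, BHJ]. A polarised manifold $(X,L)$ is *K-semistable* if $\mathrm{DF}\ge0$ for all ample test configurations, of all exponents. It is *K-polystable* if moreover every normal one with $\mathrm{DF}=0$ is a product, and *K-stable* if every such configuration is trivial. Restricting to $G$-equivariant configurations defines *$G$-equivariant K-polystability*.

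### Previous results

Codogni and Stoppa [CS, Conjecture 1] conjectured that $G$-equivariant K-polystability implies K-polystability for every reductive $G\subset\operatorname{Aut}(X,L)$. This holds for anticanonically polarised Fano varieties [DS, LWX, Zh]. For arbitrary polarised manifolds, the semistable analogue is proved in [G], where the polystable statement is left open (Question 5.5).

The conjecture expresses the expectation that K-polystability behaves like polystability in geometric invariant theory. Two companion expectations are that K-polystable varieties have reductive automorphism groups, and that K-polystable degenerations are unique. Both hold in the anticanonical Fano case [ABHX, LWX, BX]. Reductivity is also known for smooth Fano threefolds with any polarisation [ACC].

The Yau–Tian–Donaldson conjecture, in the form of [D1], predicts that K-polystability is equivalent to the existence of a constant scalar curvature Kähler (cscK) metric. It holds for Fano manifolds [CDS, Ti] and toric surfaces [D2]. Versions using stronger stability notions are now theorems [BJ, DZ, Tr].

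J. Liu [Liu] recently disproved the original form, using the irrational destabilisation mechanism of [ACGT]. His example is a fivefold with $\operatorname{Aut}^0=\mathbb G_m$, and it satisfies the Codogni–Stoppa conjecture. He asks whether the Yau–Tian–Donaldson conjecture holds when the automorphism group is discrete [Liu, §1.3].

### New results

**Theorem A.** *For every $n\ge2$ there is a K-stable polarised $n$-dimensional manifold $(X,L)$ with $\operatorname{Aut}(X)$ finite and with no cscK metric in $c_1(L)$. Moreover, there is a morphism $\pi$ from $X$ to an elliptic curve $C$ such that*
$$\{\eta\in\operatorname{Pic}^0(C):(X,L\otimes\pi^*\eta)\text{ is not K-stable}\}$$
*is a coset of the torsion subgroup.*

Thus the Yau–Tian–Donaldson conjecture fails in the smallest possible dimension, without holomorphic vector fields. Also, K-stability is not determined by $c_1(L)$, and in smooth families it is neither constructible nor open in the analytic topology.

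**Theorem B.** *For every $n\ge4$ there is a polarised $n$-dimensional manifold with $\operatorname{Aut}^0(X)=\mathbb G_m$ which is $\mathbb G_m$-equivariantly K-polystable, and even $\{\pm1\}$-equivariantly K-polystable, but is not K-polystable.*

**Theorem C.** *For every $n\ge3$ there is a K-polystable polarised $n$-dimensional manifold with $\operatorname{Aut}^0(X)=\mathbb G_a\rtimes\mathbb G_m$.*

**Theorem D.** *For every $n\ge3$ there is a K-semistable polarised $n$-dimensional manifold which degenerates, by test configurations with $\mathrm{DF}=0$, to infinitely many pairwise non-isomorphic K-polystable manifolds.*

The surface in Theorem A can be made explicit. On an elliptic curve take a non-split extension $0\to P\to E\to Q\to0$ of line bundles, with $P$ non-torsion of degree $0$ and $\deg Q=20$. Blow up $71$ points of the section $\mathbb P(Q)\subset\mathbb P(E)$, and then the nodes of $42$ of the reducible fibres. Let $D_i$ and $D_i'$ be the total transforms of the exceptional curves of the two stages. The polarisation is
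$$\mathcal O_{\mathbb P(E)}(10)-\sum_{i=1}^{42}(3D_i+D_i')-4(D_{43}+D_{44})-2\sum_{i=45}^{71}D_i .$$

### Method

Splitting the extension gives a degeneration with $\mathrm{DF}=0$, but the limiting line bundle is only nef and big. As in Zariski's example [Za], it is semiample exactly when $P$ is torsion. The degeneration therefore always obstructs a cscK metric, but yields a test configuration only in the torsion case.

The main task is to control all other test configurations. We pass to initial filtrations and use convex geometry, following [WN, Sz, CS] and, in a related setting, [Liu]. The numerical set-up adapts Donaldson's toric functional [D1] to the divisorial polytopes of [IS]. Section 6 gives a sharp lower bound for DF which does not require the initial filtration to be finitely generated. Section 7 reconstructs the test configuration in the case of equality.

## 2. Numerical data

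Fix an elliptic curve $C$ and integers $r,s\ge1$, and put $n=r+s$. For $\alpha\in\mathbb R^n$ write $|\alpha|=\sum\alpha_i$ and $j(\alpha)=\alpha_{r+1}+\dots+\alpha_n$. Let
$$\Delta=\{\alpha\in\mathbb R^n_{\ge0}:|\alpha|=1\},\qquad x=j|_\Delta:\Delta\to[0,1].$$
We give $\Delta$ and its facets the lattice-normalised Lebesgue measures. Functions on $[0,1]$ are regarded as functions on $\Delta$ through $x$.

A *profile* is a convex piecewise linear function $Z$ on $[0,1]$, with $Z(0)=0$ and rational break points, whose successive slopes
$$0=u_0/q_0<u_1/q_1<\dots<u_k/q_k=1$$
satisfy $u_{i+1}q_i-u_iq_{i+1}=1$. Let $q_Z(x)$ be the denominator of the slope at $x$.

A *datum* consists of an integer $d\ge1$, a finite set $\Sigma\subset C$, and a profile $Z_p$ for each $p\in\Sigma$. Put
$$h=d\cdot x-\sum_pZ_p,\qquad \chi=\sum_p\Big(1-\frac1{q_{Z_p}}\Big).$$
We always require $h(1)>0$, so that $h>0$ on $(0,1]$ by concavity. Define
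$$S=\frac{\int_{\partial\Delta}h-\int_\Delta\chi}{\int_\Delta h},\qquad
\mathcal D(\varphi)=\int_{\partial\Delta}h\varphi-\int_\Delta(\chi+Sh)\varphi .$$
Thus $\mathcal D(1)=0$. The datum is *balanced* if:

* **(B1)** $S<0$ and $\#\Sigma>d$;
* **(B2)** $\mathcal D(\varphi)\ge0$ for every continuous convex $\varphi$ on $\Delta$, with equality exactly when $\varphi$ is affine.

The push-forward under $x$ of the measure on $\Delta$ is $\rho\,dx$. The push-forward of the measure on $\partial\Delta$ is $\rho\sigma\,dx$, plus an atom at $0$ if $s=1$ and an atom at $1$ if $r=1$. Here
$$\rho=\frac{x^{s-1}(1-x)^{r-1}}{(s-1)!\,(r-1)!},\qquad \sigma=\frac{s(s-1)}x+\frac{r(r-1)}{1-x}.$$

**Lemma 2.1.** *Suppose that $\mathcal D(x)=0$, and that $g=h(\sigma-S)-\chi$ is negative on an interval $(x_1,x_2)$ and positive almost everywhere outside it. Then (B2) holds.*

*Proof.* On functions of $x$, the functional $\mathcal D$ is integration against $\rho g\,dx$ plus a nonnegative atom at $1$. Let $\psi(x)$ be convex, and subtract the affine function agreeing with it at $x_1$ and $x_2$. Then $\psi g\ge0$ and $\psi(1)\ge0$. Hence $\mathcal D(\psi)\ge0$, with equality exactly for affine $\psi$.

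On a standard simplex of dimension $k\ge1$, the mean of a convex function is at most its mean on the boundary, with equality exactly for affine functions. Indeed, the two means agree on affine functions. After subtracting a supporting affine function at the barycentre, radial integration bounds the first mean by $k/(k+1)$ times the second.

Write points of $\Delta$ as $((1-x)u,xv)$, with $u$ and $v$ in standard simplices. For convex $\varphi$, its mean $\bar\varphi(x)$ over $(u,v)$ is convex. The previous paragraph, applied in $u$ and in $v$, gives $\mathcal D(\varphi)\ge\mathcal D(\bar\varphi)\ge0$. Both are equalities exactly when $\varphi$ is separately affine in $u$, $v$ and $x$. In that case
$$\varphi((1-x)u,xv)=(1-x)\varphi(u,0)+x\varphi(0,v),$$
so $\varphi$ is affine. ∎

**Example 2.2.** Let $r=s=1$ and $d=20$. Take

* $42$ points with profile $\frac12(x-\frac35)_++\frac12(x-\frac45)_+$,
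* $2$ points with profile $(x-\frac35)_+$,
* $27$ points with profile $(x-\frac45)_+$.

Then $h=20x-23(x-\frac35)_+-48(x-\frac45)_+$ and $\chi=21\cdot\mathbf 1_{[3/5,4/5]}$. We find
$$h(1)=\tfrac65,\quad \int h=\tfrac{36}5,\quad\int\chi=\tfrac{21}5,\quad\int(1-x)h=\tfrac{378}{125},\quad\int(1-x)\chi=\tfrac{63}{50}.$$
So $S=-\frac5{12}$ and $\mathcal D(1-x)=0$. Since $h\le12$, the function $g=\frac5{12}h-\chi$ is negative on $(\frac35,\frac45)$ and positive almost everywhere else. The datum is balanced. It gives the surface in the introduction.

**Lemma 2.3.** *Balanced data exist for all $r,s\ge1$, with $d$ arbitrarily large.*

*Proof.* First consider the model functions $h=x$ and $\chi=k\mathbf 1_{[a,1]}$. The barycentre of $x\rho\,dx$ is $\bar x=\frac{s+1}{n+1}$. A beta integral gives
$$\mathcal D(x)=\mathcal D(x-\bar x)=\frac{2rs}{(n+1)!}-kI(a),\qquad I(a)=\int_a^1(x-\bar x)\rho\,dx.$$
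The function $I$ increases on $[0,\bar x]$, and $I(0)<0<I(\bar x)$. Let $a_*$ be its zero in this interval.

As $a\downarrow a_*$, the solution $k$ of $\mathcal D(x)=0$ tends to $+\infty$, and $-S/k$ tends to $c=\int_{a_*}^1\rho\big/\int_0^1x\rho$. The measure $(cx-\mathbf 1_{[a_*,1]})\rho\,dx$ annihilates affine functions. If $c\le1$, its integral against $x-a_*$ would be negative. So $c>1$. We can therefore fix a rational $a$ for which the solution $k_0\in\mathbb Q$ satisfies $-S>k_0>1$.

For large $N$ put $b=1-1/N$. Let $Z^N$ be the profile with slope $0$ on $[0,a]$, slope $\frac1N$ on $[a,b]$, and slopes $\frac1{N-1},\dots,\frac12,1$ on equal subintervals of $[b,1]$. Then $0\le Z^N\le2/N$. Consider
$$h=x-2k_0Z^N,\qquad\chi=k(1-1/q_{Z^N}).$$
As $N\to\infty$ these converge to the model functions, uniformly and in $L^1$ respectively. The equation $\mathcal D(x)=0$ is affine in $k$ with rational coefficients. It therefore has a rational solution $k_N\to k_0$, and the corresponding $S$ converges to the model value.

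For large $N$ we have $h(1)>0$, $0<k_N<2k_0$, $S<0$, and $-Sh>k_N$ on $[b,1]$. Thus $g>0$ on $(0,a)$ and on $(b,1)$. On $(a,b)$, the function $h$ is a nonnegative combination of $x$ and $1-x$, so $g$ is convex there. Since $\mathcal D(1)=0$, it is negative somewhere. Hence Lemma 2.1 applies.

Finally, $Z^N$ is a rational convex combination of profiles $(x-e)_+$, and these contribute nothing to $\chi$. For sufficiently divisible $d$, take $dk_N$ points with profile $Z^N$. Take a further $d(2k_0-k_N)$ points with the profiles $(x-e)_+$, in the proportions of that convex combination. This datum realises $d$ times the pair $(h,\chi)$, and $\#\Sigma=2k_0d>d$. ∎

We also need a summation formula. Call a function *DC* if it is a difference of continuous convex functions. Products of DC functions on a simplex are DC, because squares of nonnegative convex functions are convex.

**Lemma 2.4.** *If $\varphi$ is DC on $\Delta$, then*
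$$\sum_{\alpha\in\mathbb N^n,\ |\alpha|=m}\varphi(\alpha/m)=m^{n-1}\int_\Delta\varphi+\frac{m^{n-2}}2\int_{\partial\Delta}\varphi+o(m^{n-2}).$$

*Proof.* Consider a convex function on a segment subdivided with mesh $1/m$. On each cell except the first, the difference between the mean of the endpoint values and the mean of the function is bounded by the second difference at the left endpoint. These second differences telescope. So the trapezoid sum differs from $m$ times the integral by at most a constant times the modulus of continuity at scale $1/m$. This proves the case $n=2$.

In general, use coordinates $(y,t)$ on $\Delta$, with $y$ in a standard simplex of one dimension less and $0\le t\le1-|y|$. Summing over $t$ gives, uniformly in $y$,
$$m\,\psi(y)+\tfrac12\big(\varphi(y,0)+\varphi(y,1-|y|)\big)+o(1),$$
where $\psi(y)=(1-|y|)\int_0^1\varphi(y,\theta(1-|y|))\,d\theta$. The function $\psi$ is DC. Now sum over $y$ and use induction. ∎

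## 3. The varieties

Fix a balanced datum, and line bundles $P,Q$ on $C$ of degrees $0$ and $d$. An *extension* is an exact sequence
$$0\to P\otimes U_P\to E\to Q\otimes U_Q\to0$$
with $U_P,U_Q$ finite-dimensional vector spaces. Its *type* is $(\dim U_P,\dim U_Q)$. Its class is a matrix
$$e\in\operatorname{Hom}(U_Q,U_P)\otimes H,\qquad H=\operatorname{Ext}^1(Q,P)\cong\mathbb C^d.$$

A *morphism* of extensions is a bundle map preserving the $P$-parts. Since $\operatorname{Hom}(Q,P)=0$, a morphism is the same as a pair of linear maps $(\phi,\psi)$ with $\phi e=e'\psi$. Subobjects, direct summands and $\operatorname{Aut}(E)$ are taken in this category. In particular, a subobject is a pair of subspaces $U'_P,U'_Q$ with $e(U'_Q)\subset U'_P\otimes H$.

Let $E$ have type $(r,s)$. Extend $h$ and the $Z_p$ to homogeneous functions of degree one on $\mathbb R^n_{\ge0}$. Define $\mathcal E_m\subset S^mE$ to equal $S^mE$ away from $\Sigma$, and near $p\in\Sigma$ to have the basis
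$$z^{\lceil Z_p(\alpha)\rceil}y^\alpha,\qquad \alpha\in\mathbb N^n,\ |\alpha|=m .$$
Here $z$ is a local parameter, and $y_1,\dots,y_n$ is a local frame of $E$ whose first $r$ members span $P\otimes U_P$. The definition is independent of the frame, because $Z_p$ is nondecreasing in $x$. Put
$$\pi:X=X(E)=\operatorname{Proj}_C\bigoplus_m\mathcal E_m\longrightarrow C,$$
and let $L$ be the tautological $\mathbb Q$-line bundle.

Near $p$, this is an étale base change of the toric variety over $\mathbb A^1$ with polyhedron $\{(\alpha,t):\alpha\in\Delta,\ t\ge Z_p(\alpha)\}$. The condition on consecutive slopes says that the vertices are unimodular, so $X$ is smooth of dimension $n$. It is obtained from the bundle of quotients $\mathbb P(E)$ by blowing up $\mathbb P(Q\otimes U_Q)_p$ for each $p\in\Sigma$, and then successively blowing up intersections of adjacent fibre components. The components over $p$ are labelled by the slopes of $Z_p$.

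From now on $\ell$ is a sufficiently divisible positive integer, enlarged when necessary. Degrees $m$ are multiples of $\ell$ unless stated otherwise. We have $\pi_*L^m=\mathcal E_m$. Write
$$R=R(E)=\bigoplus_{\ell\mid m}H^0(C,\mathcal E_m),\qquad K=\mathbb C(C),\qquad V=E\otimes K .$$

Choose a full flag of subobjects $0=E_0\subset\dots\subset E_n=E$ with $E_r=P\otimes U_P$. The quotient $M_k=E_k/E_{k-1}$ is $P$ for $k\le r$ and $Q$ for $k>r$. Order exponents lexicographically, comparing $\alpha_n$ first.

A nonzero $f\in S^mV$ then has a leading exponent $\nu(f)=\alpha$. Its leading coefficient is a rational section of $M^\alpha=\bigotimes M_k^{\alpha_k}$. Leading terms are multiplicative. The resulting filtration of $\mathcal E_m$ has quotients
$$B_\alpha=M^\alpha\Big(-\sum_p\lceil Z_p(\alpha)\rceil\,p\Big),\qquad
\deg B_\alpha=h(\alpha)-\sum_p\big(\lceil Z_p(\alpha)\rceil-Z_p(\alpha)\big).\tag{3.1}$$
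If $j(\alpha)=0$, then $B_\alpha=P^m$. If $j(\alpha)\ge1$, then $\deg B_\alpha>0$, because the profiles vanish near $0$, $h>0$ on $(0,1]$, and $\ell$ is large.

Let $\mathcal E_m^{\le i}\subset\mathcal E_m$ be the subbundle spanned by the basis elements with $j(\alpha)\le i$.

**Lemma 3.1.** *An extension is an ample vector bundle if and only if $P$ is not a direct summand, that is, if and only if the rows of $e$ are linearly independent over $\mathbb C$. If $E$ is ample of type $(r,s)$, then $\mathcal E^{\le i}_m$ is ample for $1\le i\le m$, and $L$ is ample.*

*Proof.* A bundle on $C$ is ample if and only if all its nonzero quotient bundles have positive degree [Ha]. So a non-ample extension has a stable quotient $G$ of degree at most $0$. Since $\operatorname{Hom}(Q,G)=0$, some copy of $P$ in $P\otimes U_P$ maps nontrivially to $G$. By stability this map is an isomorphism, so that copy is a direct summand. The converse is clear.

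Suppose $E$ is ample. The bundle $\mathcal E_m^{\le1}$ is a quotient of $S^{m-1}(P\otimes U_P)\otimes E$, so it is ample. The bundle $\mathcal E_m^{\le i}/\mathcal E_m^{\le1}$ is an iterated extension of line bundles of positive degree. Hence $\mathcal E_m^{\le i}$ is ample. Finally, $L^m$ is the restriction of $\mathcal O(1)$ under the embedding $X\subset\mathbb P(\mathcal E_m)$. ∎

**Lemma 3.2.** *The group $\operatorname{Aut}(E)/\mathbb G_m$ is the identity component of $\operatorname{Aut}(X)$ and has finite index. Only finitely many isomorphism classes of extensions $E'$ of type $(r,s)$ satisfy $X(E')\cong X(E)$.*

*Proof.* An isomorphism $X(E)\to X(E')$ respects the Albanese maps $\pi$. It induces an automorphism of $(C,\Sigma)$ and a permutation of the labels of the fibre components. There are finitely many possibilities for these. Since $\operatorname{Aut}(E)$ is connected, it suffices to show that an isomorphism over $C$ preserving the labels comes from an isomorphism of extensions.

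Such an isomorphism induces a map $\mathbb P(E)\dashrightarrow\mathbb P(E')$ over $C$ which is an isomorphism in codimension one. Both sides have relative Picard number one, so it is an isomorphism. It is therefore given by $E'\cong E\otimes\eta$, with $\deg\eta=0$.

This isomorphism preserves the centres of the first blow-ups. So the induced map from the $P$-part of $E'$ to $Q\otimes\eta\otimes U_Q$ vanishes on $\Sigma$. Since $\#\Sigma>d$, that map is zero. The $P$-parts therefore correspond, and $\eta$ is trivial. ∎

A decreasing $\mathbb Z$-filtration of $E$ by subobjects induces filtrations of the spaces $S^mV$, and hence of $R$. We can now state the main theorem.

**Theorem 3.3.** *Let the datum be balanced, and let $E$ be an ample extension of type $(r,s)$.*

1. *If $P$ is torsion, then $(X,L)$ is not K-polystable. For any $P$, there is no cscK metric in $c_1(L)$.*
2. *If $P$ is not torsion, then $(X,L)$ is K-semistable. Up to a shift of the linearisation, its normal ample test configurations with $\mathrm{DF}=0$ are exactly those induced by $\mathbb Z$-filtrations of $E$ by subobjects with $\operatorname{gr}E$ ample. The central fibre is $X(\operatorname{gr}E)$. The configuration is a product if and only if the filtration splits.*

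## 4. Deduction of Theorems A–D

Take $P$ non-torsion. In each case choose a balanced datum of the required type with $d\ge2n$, using Lemma 2.3.

Call an extension of type $(k,1)$, with $k\geq1$, *basic* if the $k$ entries of its class are linearly independent in $H$. A basic extension is ample and has only scalar endomorphisms. Its proper subobjects lie in its $P$-part, so it has no proper nonzero ample subobject.

If $\operatorname{gr}E$ is ample, then every nonzero step of the filtration is ample. If every step is a direct summand of $E$, then the filtration splits.

**Proof of Theorem A.** Let $E$ be basic of type $(n-1,1)$. By Lemma 3.2 and Theorem 3.3, $\operatorname{Aut}(X)$ is finite, $(X,L)$ is K-stable, and there is no cscK metric.

Tensoring $E$, $P$ and $Q$ by $\eta\in\operatorname{Pic}^0(C)$ leaves $X$ unchanged and replaces $L$ by $L\otimes\pi^*\eta$. This polarisation is K-stable exactly when $P\otimes\eta$ is not torsion. For the line bundle $L^\ell$, the exceptional coset is therefore that of $P^{-\ell}$. ∎

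**Proof of Theorem B.** Let $E=E'\oplus E''$, with $E'$ and $E''$ basic of types $(n-3,1)$ and $(1,1)$. Choose them so that their $n-2$ entries together are linearly independent. The equation $\phi e=e\psi$ gives $\operatorname{End}(E)=\mathbb C^2$, so $\operatorname{Aut}^0(X)=\mathbb G_m$.

A subobject invariant under $\operatorname{diag}(1,-1)$ is a direct sum of subobjects of $E'$ and $E''$. If it is nonzero and ample, it is $E'$, $E''$ or $E$. Hence every $\{\pm1\}$-equivariant normal test configuration with $\mathrm{DF}=0$ is a product.

On the other hand, the subobject $E'''$ given by $(U_P,\mathbb C\cdot(1,1))$ is basic, and $E/E'''=Q$ is ample. The columns of $e$ are independent, so $Q$ is not a subobject of $E$. Thus $E'''\subset E$ does not split. It gives a normal non-product test configuration with $\mathrm{DF}=0$. ∎

**Proof of Theorem C.** Let $E=E'\oplus Q$, with $E'$ basic of type $(n-2,1)$. A subobject with $U_Q'\not\subset\ker e$ has $U'_P=U_P$. It is therefore either $E$ or a complement to the summand $Q$. The only nonzero ample subobject with $U'_Q\subset\ker e$ is $Q$. So all ample subobjects are direct summands, and $(X,L)$ is K-polystable.

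An automorphism of $E$ is determined by $\psi\in GL_2$, which can be any element preserving the line $\ker e$. Thus $\operatorname{Aut}^0(X)$ is a Borel subgroup of $PGL_2$. ∎

**Proof of Theorem D.** Let $E$ have type $(n-2,2)$, with all its entries linearly independent. Each line $t\subset U_Q$ gives a basic subobject $E^t=(U_P,t)$. Hence it gives a degeneration with $\mathrm{DF}=0$ to $X(E^t\oplus Q)$, which is K-polystable by the previous proof.

The span in $H$ of the entries of an extension is an isomorphism invariant, and for $E^t\oplus Q$ it determines $t$. By Lemma 3.2, infinitely many isomorphism classes of central fibres occur. ∎

It remains to prove Theorem 3.3.

## 5. Test configurations from subobjects

We use the following facts from [BHJ, §§2–3]. Ample test configurations correspond to finitely generated multiplicative decreasing $\mathbb Z$-filtrations $F$ of $R$, for sufficiently divisible $\ell$. The central fibre is $\operatorname{Proj}\operatorname{gr}_FR$. If it is reduced, the total space is normal.

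For $0\ne f\in R_m$ put $\operatorname{wt}f=\max\{\lambda:f\in F^\lambda R_m\}$. Shifting the linearisation adds a constant multiple of $m$ to the weights. Let $w(m)$ be the sum of the weights of $\operatorname{gr}_FR_m$, and write
$$\dim R_m=a_0m^n+a_1m^{n-1}+\cdots,\qquad w(m)=b_0m^{n+1}+b_1m^n+\cdots.$$
Then $\mathrm{DF}=2(a_1b_0-a_0b_1)/a_0^2$.

Where $Z_p$ has slope with denominator $q$, the rounding error in (3.1) is periodic in $j$ with mean $\frac12(1-\frac1q)$. Since $\mathcal E_m$ is ample, $\dim R_m=\sum_\alpha\deg B_\alpha$. Lemma 2.4 now gives $a_0=\int_\Delta h$ and $2a_1=Sa_0$. Hence
$$a_0\,\mathrm{DF}=Sb_0-2b_1.\tag{5.1}$$
Likewise, for a linear function $\xi$ on $\mathbb R^n$, the identity $\mathcal D(\xi)=0$ gives
$$\sum_{|\alpha|=m}\xi(\alpha)\deg B_\alpha=\Big(m^{n+1}+\frac S2m^n\Big)\int_\Delta h\xi+o(m^n).\tag{5.2}$$
So a test configuration whose total weight is (5.2) has $\mathrm{DF}=0$.

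Now let $F$ be induced by a filtration of $E$ by subobjects. There are local frames adapted to both this filtration and $P\otimes U_P$. Hence $\operatorname{gr}\mathcal E_m$ is the sheaf $\mathcal E_m$ of the extension $\operatorname{gr}E$, and
$$\operatorname{gr}_FR\subset R(\operatorname{gr}E).\tag{5.3}$$

A ratio of two elements of $V$ is a ratio of two elements of some $R_m$. So $F$ determines the filtration of $E$, up to a shift. By Lemma 3.2, one-parameter subgroups of $\operatorname{Aut}(X)$ come from gradings of $E$. Thus $F$ is the filtration of a product configuration exactly when the filtration of $E$ splits.

**The configurations in Theorem 3.3(2).** Suppose $\operatorname{gr}E$ is ample. Then $H^1(\operatorname{gr}\mathcal E_m)=0$ by Lemma 3.1, so (5.3) is an equality. We obtain a normal ample test configuration with central fibre $X(\operatorname{gr}E)$. Computing with a flag of graded subobjects of $\operatorname{gr}E$ shows that its total weight has the form (5.2). So $\mathrm{DF}=0$.

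**Proof of Theorem 3.3(1).** Suppose $P$ is torsion. Give $P\otimes U_P$ weight $1$ and the quotient weight $0$. Then $R(\operatorname{gr}E)=\bigoplus_\alpha H^0(B_\alpha)$.

This ring is finitely generated. Indeed, on each of finitely many rational cones, $B_\alpha$ is the round-down of a $\mathbb Q$-divisor depending linearly on $\alpha$. This divisor has positive degree or is torsion, so it is semiample. Multisection rings of semiample $\mathbb Q$-divisors are finitely generated [Za].

By Lemma 3.1, $H^1(\mathcal E_m^{\le i})=0$ for $i\ge1$. So (5.3) is an equality in every bidegree $(m,j)$ with $j\ne1$. In particular $\operatorname{gr}_FR$ contains the square of every bihomogeneous element of $R(\operatorname{gr}E)$. By the Artin–Tate lemma it is finitely generated. It is also a domain, so $F$ defines a normal ample test configuration. Its total weight is
$$w(m)=\sum_{i=0}^{m-1}h^0(\mathcal E_m^{\le i})=\sum_\alpha(m-j(\alpha))\deg B_\alpha+O(m^{r-1}).$$
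Hence $\mathrm{DF}=0$. The configuration is not a product, because $E$ does not split. So $(X,L)$ is not K-polystable.

A cscK manifold is K-polystable [BDL], so $c_1(L)$ contains no cscK metric. For arbitrary $P$, tensor the extension by $P^{-1}$. This changes neither $X$ nor $c_1(L)$. ∎

## 6. A lower bound for the Donaldson–Futaki invariant

From now on $P$ is not torsion. Then $H^1(B_\alpha)=0$ for all $\alpha\neq0$. So the filtration of $R_m$ by leading exponents has quotients $W_\alpha=H^0(B_\alpha)$, of dimension $\deg B_\alpha$.

**Proposition 6.1.** *Every ample test configuration of $(X,L)$ has $\mathrm{DF}\ge0$. If $\mathrm{DF}=0$, there is a linear function $\xi$ on $\mathbb R^n$ such that*
$$\operatorname{wt}f\le\xi(\nu(f))\quad\text{for all }0\ne f\in R_m,\tag{6.1}$$
$$\sum_{|\alpha|=m}\xi(\alpha)\dim W_\alpha-w(m)=o(m^n).\tag{6.2}$$

*Proof.* Shift so that the weights on $R_m$ lie between $m$ and a constant times $m$. For real $\lambda$ put $F^\lambda=F^{\lceil\lambda\rceil}$.

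Let $F^\lambda W_\alpha$ consist of $0$ and the leading coefficients of the elements of $F^\lambda R_m$ with leading exponent $\alpha$. These filtrations are multiplicative, and
$$w(m)=\sum_{|\alpha|=m}w_\alpha,\qquad w_\alpha=\int_0^\infty\dim F^\lambda W_\alpha\,d\lambda .$$

**Step 1: asymptotic invariants.** The largest weight on $W_\alpha$ is superadditive in $\alpha$. Let $T(\alpha)$ be its homogenisation: evaluate at $k\alpha$, divide by $k$, and take the limit over divisible $k$. This defines a concave homogeneous function on the open orthant, which bounds the weights on $W_\alpha$ from above. Put
$$\Omega=\{(\alpha,\lambda):\alpha\in\mathbb R^n_{>0},\ \lambda<T(\alpha)\}.$$

When $F^\lambda W_\alpha\ne0$, regard it as a linear series in $M^\alpha$. Let $o_p(\alpha,\lambda)$ be its vanishing order at $p\in C$, and $\delta(\alpha,\lambda)$ the degree of its moving part. Each $o_p$ is subadditive, and
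$$\delta=d\cdot j(\alpha)-\sum_{p\in C}o_p.$$
Hence $\delta$ and $\delta+\sum_{p\in\Sigma}o_p$ are superadditive.

Homogenising gives continuous homogeneous functions on $\Omega$: convex functions $\hat o_p\le o_p$, and a concave function $\hat\delta\ge0$. For $p\in\Sigma$ we have $\hat o_p\ge Z_p(\alpha)$, and $\hat\delta\le h(\alpha)$. Both are equalities when $\lambda\le0$. By concavity, $\hat\delta>0$ throughout $\Omega$.

Put $\theta_p=\lceil\hat o_p\rceil-\hat o_p$. Since $o_p$ is an integer and $\delta+\sum_\Sigma o_p\le\hat\delta+\sum_\Sigma\hat o_p$, we get
$$\delta\le\hat\delta-\sum_{p\in\Sigma}\theta_p.\tag{6.3}$$

Define
$$\Phi(\alpha)=\int_0^{T(\alpha)}\hat\delta(\alpha,\lambda)\,d\lambda\ \le\ h(\alpha)T(\alpha).$$
This is the area of a two-dimensional slice of a convex set. By the Brunn–Minkowski inequality, $\sqrt\Phi$ is concave.

A bounded concave function on the interior of a simplex extends continuously to the simplex [Ro, Theorem 10.3]. We extend $T$ and $\sqrt\Phi$ in this way. In particular, $\Phi$ is DC on $\Delta$.

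**Step 2: $b_0\ge\int_\Delta\Phi$.** Fix a point $p_0\notin\Sigma$. Consider the semigroup of triples $(\alpha,\lambda,\operatorname{ord}_{p_0}c)$, with $\lambda\in\mathbb Z_{\ge1}$ and $0\ne c\in F^\lambda W_\alpha$. It has $w(m)$ elements with $|\alpha|=m$. It generates the lattice of all integer triples for which $\ell$ divides $|\alpha|$. By Okounkov's counting theorem [LM, Proposition 2.1], $b_0$ is the volume of the slice $|\alpha|=1$ of its closed convex cone.

Let $(\alpha,\lambda)\in\Omega$ be rational, with $\lambda>0$. Choose a small rational $\epsilon>0$ with $((1-\epsilon)\alpha,\lambda)\in\Omega$. For large divisible $k$, the series $Y=F^{k\lambda}W_{k\alpha}$ contains the product of a nonzero section with the very ample series $W_{k\epsilon\alpha}$. So $Y$ maps $C$ birationally onto its image. Its powers therefore satisfy
$$\dim Y^i=i\,\delta(k\alpha,k\lambda)+O(1).$$
It follows that the fibre of the cone over $(\alpha,\lambda)$ has length at least $\delta(k\alpha,k\lambda)/k$. Letting $k\to\infty$ and integrating proves the claim.

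**Step 3: the rounding terms.** We claim that for $p\in\Sigma$,
$$\sum_{|\alpha|=m,\ \alpha_i>0}\int_0^{T(\alpha)}\theta_p\,d\lambda\ \ge\ \frac{m^n}2\int_\Delta\Big(1-\frac1{q_{Z_p}}\Big)T-o(m^n).\tag{6.4}$$

Consider the part of $\Omega$ with $|\alpha|=1$ and $\lambda>0$. Over each region where $Z_p$ is linear, the set $\{\hat o_p=Z_p\}$ is convex, so its boundary has measure zero. We can therefore cover all but an arbitrarily small volume by finitely many disjoint compact boxes of the following two kinds.

On a box of the first kind, $\hat o_p=Z_p$ and $Z_p$ is linear. On its dilate by $m$, the mean of $\theta_p$ over integral $\alpha$ and real $\lambda$ tends to $\frac12(1-1/q_{Z_p})$, by periodicity.

On a box of the second kind, $\hat o_p>Z_p$. Since $\hat o_p(\alpha,0)=Z_p(\alpha)$, convexity bounds the slope of $\hat o_p$ in $\lambda$ below by a positive constant on this box. The same bound holds on all its dilates. Between two consecutive integer values, a convex increasing function lies below its chord. So $\theta_p$ has mean at least $\frac12$ on each such interval. On each vertical segment of the dilated box, the two remaining end intervals have bounded length. Hence the mean of $\theta_p$ is at least $\frac12-o(1)$.

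Since $\theta_p\ge0$ everywhere, (6.4) follows.

**Step 4: summation.** Since $C$ is elliptic, a nonzero $F^\lambda W_\alpha$ has dimension at most $\max(\delta,1)$. By (6.3), for integral $\alpha$ and $(\alpha,\lambda)\in\Omega$ we have
$$\dim F^\lambda W_\alpha\le\hat\delta-\sum_{p\in\Sigma}\theta_p+(\#\Sigma+1)\,\mathbf 1_{\{\hat\delta<\#\Sigma+1\}}.$$
The last term contributes $o(m^n)$ to $w(m)$, because $\hat\delta$ is positive, continuous and homogeneous on $\Omega$.

There are $O(m^{n-2})$ exponents on the boundary of the orthant. Fix an interior exponent $\beta$. Multiplying by a nonzero element of $W_\beta$ gives, uniformly in such $\alpha$,
$$w_\alpha\le w_{\alpha+\beta}\le\Phi(\alpha+\beta)+O(m)=\Phi(\alpha)+o(m^2).$$

Combining these estimates with (6.4) and Lemma 2.4 yields
$$w(m)\le m^{n+1}\int_\Delta\Phi+\frac{m^n}2\Big(\int_{\partial\Delta}\Phi-\int_\Delta\chi T\Big)+o(m^n).$$
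By Step 2, $b_0=\int_\Delta\Phi$, and so $2b_1\le\int_{\partial\Delta}\Phi-\int_\Delta\chi T$. Substituting in (5.1) gives
$$a_0\,\mathrm{DF}\ \ge\ \mathcal D(-T)+\int_{\partial\Delta}(hT-\Phi)+(-S)\int_\Delta(hT-\Phi).\tag{6.5}$$
All three terms are nonnegative, by (B1) and (B2). Thus $\mathrm{DF}\ge0$.

Suppose $\mathrm{DF}=0$. Then $T$ is a linear function $\xi$, and $\Phi=h\xi$. So $b_0=\int_\Delta h\xi$ and $2b_1=Sb_0$, and (6.2) follows from (5.2).

Inequality (6.1) holds for interior exponents by the definition of $T$. For arbitrary $f$, apply it to $f^kg$ with $\nu(g)$ interior, and let $k\to\infty$. ∎

## 7. The case of equality

Let $(\mathcal X,\mathcal L)$ be a normal ample test configuration with $\mathrm{DF}=0$. Let $F$ be its filtration, and let $\xi(\alpha)=\sum\xi_k\alpha_k$ be as in Proposition 6.1. Put $A=\operatorname{gr}_FR$, bigraded by degree and weight. We may assume that $A$ is generated in degree $\ell$.

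We show that $F$ is induced by a filtration of $E$ by subobjects with $\operatorname{gr}E$ ample. This will complete the proof of Theorem 3.3.

### Step 1: most elements attain equality in (6.1)

The weights on $W_\alpha$ are integers at most $\xi(\alpha)$. For each $\epsilon>0$, the dimension of $W_\alpha$ is at least a positive constant times $m$ when $j(\alpha)\ge\epsilon m$. So (6.2) shows that the fractional part of $\xi(\alpha)$ tends to zero in density as $|\alpha|\to\infty$.

Let $\beta\in\mathbb Z^n$ with $|\beta|$ divisible by $\ell$. We can choose $\alpha$ so that $\xi(\alpha)$ and $\xi(\alpha+\beta)$ both have arbitrarily small fractional part. Hence $\xi(\beta)\in\mathbb Z$. Now (6.2) gives
$$\varepsilon_m:=\sum_{|\alpha|=m}\dim\big(W_\alpha/F^{\xi(\alpha)}W_\alpha\big)=o(m^n).\tag{7.1}$$

Call a nonzero $f\in R_m$ *exact* if $\operatorname{wt}f=\xi(\nu(f))$. Let $G_m$ be the set of leading exponents of exact elements of $R_m$. By (7.1),
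$$\#G_m=(1-o(1))\dim_KS^mV.\tag{7.2}$$

For a nonzero bihomogeneous $a\in A$, let $\nu(a)$ be the least leading exponent of a lift of $a$. Call $a$ *exact* if its weight is $\xi(\nu(a))$.

The class of an exact $f$ is exact and has the same leading exponent. Otherwise, subtracting from $f$ a lift with smaller leading exponent would contradict (6.1). Also by (6.1), a product of exact elements of $R$ is exact. It follows that if $a,b\in A$ are exact, then $ab$ is nonzero and exact, and
$$\nu(ab)=\nu(a)+\nu(b).$$

The filtration by $\nu$ of the weight $\lambda$ part of $A_m$ has quotients $\operatorname{gr}_F^\lambda W_\alpha$. Therefore:

$(*)$ *In any bigraded subspace of $A_m$, a bihomogeneous basis adapted to $\nu$ has at most $\varepsilon_m$ members that are not exact.*

### Step 2: $A$ is a domain

The ring $A$ is the quotient of the normal finitely generated domain $\bigoplus_mH^0(\mathcal X,\mathcal L^m)$ by the coordinate of $\mathbb A^1$. So $A$ is equidimensional of dimension $n+1$ and has no embedded primes. The Hilbert function of any nonzero bigraded ideal thus grows like a positive multiple of $m^n$.

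By $(*)$, every such ideal contains an exact element. Products of exact elements are nonzero, so $A$ is a domain. In particular,
$$\operatorname{wt}(fg)=\operatorname{wt}f+\operatorname{wt}g.$$

### Step 3: a valuation refining the weight

Let $0\ne a\in A_{m'}$ be bihomogeneous. Choose a bihomogeneous basis of $A_m$ adapted to both filtrations $b\mapsto\nu(b)$ and $b\mapsto\nu(ab)$. Apply $(*)$ to $A_m$ and to $aA_m$. For all but $\varepsilon_m+\varepsilon_{m+m'}$ basis elements $b$, both $b$ and $ab$ are exact. For large $m$ such a $b$ exists, and we define
$$\mu(a)=\nu(ab)-\nu(b)\in\mathbb Z^n.$$

If $b'$ is another choice, then $\nu(ab)+\nu(b')=\nu(abb')=\nu(ab')+\nu(b)$. So $\mu$ is well defined. By taking products, one $b$ can be chosen to serve for any finite set of elements $a$. It follows that $\mu(aa')=\mu(a)+\mu(a')$. It also follows that
$$\mu(a+a')\le\max(\mu(a),\mu(a'))$$
when $a,a'$ have the same bidegree and $a+a'\ne0$.

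For $0\ne f\in R_m$, let $\mu(f)$ be the value of $\mu$ on the class of $f$ in $A$. Then
$$|\mu(f)|=m,\qquad\operatorname{wt}f=\xi(\mu(f)),\qquad\mu(f)=\nu(f)\ \text{ if $f$ is exact}.\tag{7.3}$$
Put $\omega(f)=(\operatorname{wt}f,-\mu(f))\in\mathbb Z\times\mathbb Z^n$, ordered lexicographically. Then $\omega$ is additive on products, and $\omega(f+g)\ge\min(\omega(f),\omega(g))$ on each $R_m$. Hence $\omega(f/g)=\omega(f)-\omega(g)$ defines a valuation of $\mathbb C(X)$, trivial on $\mathbb C$.

### Step 4: $\omega$ is trivial on $K$

Let $\tilde C\to C$ be a connected étale double cover, with involution $\iota$. Pull back the datum, the extension and the flag. The functions $h$ and $\chi$ double, so the new datum is balanced. The pull-back of $P$ is not torsion, and the pull-back of $E$ is ample. Thus everything proved so far applies to $\tilde X=X\times_C\tilde C$.

Choose a normal test configuration $\mathcal Y$ dominating both $\mathcal X$ and $X\times\mathbb A^1$. Then $\mathcal Y\times_C\tilde C$, with the pull-back of $\mathcal L$, is a normal semiample test configuration for $\tilde X$. The intersection formula for DF [BHJ, §3] shows that DF is unchanged by birational pull-back between normal configurations, and by étale covers. So the ample model of $\mathcal Y\times_C\tilde C$ is normal and has $\mathrm{DF}=0$. Its filtration is $\iota$-invariant and restricts to $F$ on $R$.

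Let $\tilde\xi$ and $\tilde\omega$ be the associated linear function and valuation. Recall that $\xi$ and $\tilde\xi$ are the homogenised largest weights. Clearly $\tilde\xi\ge\xi$. Conversely, a section $f$ on $\tilde X$ satisfies
$$2\operatorname{wt}f\le\operatorname{wt}(f\cdot\iota f)\le2\xi(\nu(f)),$$
because $f\cdot\iota f\in R$. So $\tilde\xi=\xi$. Exact elements of $R$ therefore remain exact, and $\tilde\omega$ extends $\omega$.

By construction, $\tilde\omega$ is $\iota$-invariant. If it were nontrivial on $\mathbb C(\tilde C)$, its centre would be a point of $\tilde C$ fixed by $\iota$. There is no such point. Hence $\omega$ is trivial on $K$.

### Step 5: $F$ is induced by a filtration of $V$

Extend $\omega$ to nonzero $f\in S^kV$, for every $k\ge1$, by
$$\omega(f)=\tfrac1\ell\big(\omega(f^\ell/g)+\omega(g)\big),\qquad0\ne g\in R_{k\ell}.$$
This extends $\operatorname{wt}$ and $\mu$, with rational values. The valuation properties and the first two identities in (7.3) persist. By Step 4, elements of $S^kV$ with distinct values of $\mu$ are linearly independent over $K$.

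Choose a $K$-basis $v_1,\dots,v_n$ of $V$ adapted to $\omega$, so that $\omega(\sum c_iv_i)=\min_{c_i\ne0}\omega(v_i)$. For each $\alpha\in G_m$ choose an exact $f_\alpha$ with leading exponent $\alpha$.

The vectors $\mu(v_i)$ are distinct. Indeed, suppose $\mu(v_i)=\mu(v_k)$ with $i\ne k$. Then the $2\,\#G_m$ elements $v_if_\alpha$ and $v_kf_\alpha$ of $S^{m+1}V$ are linearly independent, which contradicts (7.2).

Each $\mu(v_i)$ lies in $\Delta$. Otherwise it has a negative coordinate. Then $\mu(v_i^mf_\alpha)=m\mu(v_i)+\alpha$ lies outside the orthant for a positive proportion of $\alpha\in G_m$. Together with $G_{2m}$, this gives more than $\dim S^{2m}V$ distinct values of $\mu$ on $S^{2m}V$, which is impossible.

The differences $\mu(v_i)-\mu(v_k)$ are integral, because $v_i/v_k\in\mathbb C(X)$. Two distinct points of $\Delta$ with integral difference are both vertices. So, after reordering, $\mu(v_k)$ is the $k$-th vertex. The monomials $v^\alpha$ then have distinct values, and
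$$\operatorname{wt}\Big(\sum c_\alpha v^\alpha\Big)=\min\{\xi(\alpha):c_\alpha\ne0\}.$$
Thus $F$ is induced by a filtration of $V$ with weights $\xi_1,\dots,\xi_n$. The differences of these weights are integers. After a shift, we may assume that all $\xi_k$ are integers.

Now choose a basis $v'_1,\dots,v'_n$ adapted both to this filtration and to the flag, with $v_1',\dots,v'_k$ spanning $E_k\otimes K$. Its weights $\xi'_k$ are a permutation of the $\xi_k$. The leading monomial of $f$ occurs in its expansion in this basis, so $\operatorname{wt}f\le\xi'(\nu(f))$. Hence $\xi\le\xi'$ on every $G_m$, and so on $\Delta$ by (7.2). Since $\sum\xi_k=\sum\xi'_k$, we conclude that
$$\operatorname{wt}v'_k=\xi_k\quad\text{for all }k.\tag{7.4}$$

### Step 6: the filtration is by subobjects

Fix any $p\in C$, with local ring $\mathcal O$. We claim that $E$ has a local frame $y_1,\dots,y_n$ at $p$, adapted to the flag, with $\operatorname{wt}y_k=\xi_k$.

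First we find an exact $f$ whose leading exponent $\alpha$ and leading coefficient $c$ satisfy
$$\operatorname{ord}_pc<\min_k\alpha_k.\tag{7.5}$$
Let $\alpha/m$ range over a small closed ball in the interior of $\Delta$ on which all profiles vanish. There $W_\alpha=H^0(M^\alpha)$, and its sections realise every vanishing order $0,\dots,\deg M^\alpha-2$ at $p$. By (7.1), for some such $\alpha$ the subspace $F^{\xi(\alpha)}W_\alpha$ has codimension $o(m)$. It therefore contains a section of order $o(m)$ at $p$. For large $m$ this gives (7.5).

Work in any local frame adapted to the flag. Put $f_n=f$, and let $f_{k-1}$ be the top coefficient of $f_k$ as a polynomial in the $k$-th variable. Then $f_k\in S^\bullet E_k$ is regular at $p$, with leading exponent $(\alpha_1,\dots,\alpha_k)$ and leading coefficient $c$. Up to factors in $K^*$, the same polynomials result from using the basis $v'$. So (7.4) gives
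$$\operatorname{wt}f_k=\sum_{i\le k}\xi_i\alpha_i.$$

Suppose $y_1,\dots,y_{k-1}$ have been found. They have the same weights as $v'_1,\dots,v'_{k-1}$, so they form a basis of $E_{k-1}\otimes K$ adapted to the weight filtration. Among the elements $y$ completing them to a local frame of $E_k$, choose one of largest weight $\tau$. We have $\tau\le\xi_k$. Suppose, for a contradiction, that $\tau<\xi_k$.

By (7.4), there is $u\in E_{k-1}\otimes K$ with $\operatorname{wt}(y+u)=\xi_k$. Then $\operatorname{wt}u=\tau$. Expand
$$f_k=\sum_{i=0}^{\alpha_k}(y+u)^ig_i,\qquad g_i\in K[y_1,\dots,y_{k-1}].$$
We have $\operatorname{wt}g_i\ge\operatorname{wt}f_k-i\xi_k$. Equality holds for $g=g_{\alpha_k}$, which is a unit multiple of $f_{k-1}$.

Setting $y=0$ shows that $\sum_iu^ig_i$ has coefficients in $\mathcal O$. Since $\tau<\xi_k$, its part of lowest weight is $\bar u^{\alpha_k}\bar g$, where bars denote parts of lowest weight in $y_1,\dots,y_{k-1}$. The leading monomial of $g$ occurs in $\bar g$.

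Write $\operatorname{ord}_p$ of a polynomial for the least order of its coefficients. Gauss's lemma gives
$$0\le\alpha_k\operatorname{ord}_p\bar u+\operatorname{ord}_p\bar g\le\alpha_k\operatorname{ord}_p\bar u+\operatorname{ord}_pc.$$
By (7.5), $\operatorname{ord}_p\bar u\ge0$. So $y+\bar u$ also completes the frame. But $y+\bar u=(y+u)-(u-\bar u)$ has weight greater than $\tau$, a contradiction. This proves the claim.

Let $\mathcal F^\lambda\subset E$ be the subbundle with generic fibre $\{\operatorname{wt}\ge\lambda\}$. By the claim, it is locally spanned by the $y_k$ with $\xi_k\ge\lambda$. So $\mathcal F^\lambda\cap(P\otimes U_P)$ is a subbundle filtered by copies of $P$. Likewise, the image of $\mathcal F^\lambda$ in $Q\otimes U_Q$ is a subbundle filtered by copies of $Q$.

A degree zero subbundle of a trivial bundle on $C$ is constant. Hence these two bundles have the form $P\otimes U_P^\lambda$ and $Q\otimes U_Q^\lambda$. Each $\mathcal F^\lambda$ is therefore a subobject.

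### Step 7: $\operatorname{gr}E$ is ample

Suppose not. By Lemma 3.1, $\operatorname{gr}E=P\oplus E'$ as an extension. Grade $R(\operatorname{gr}E)$ by the exponent $\alpha_1$ of this summand $P$.

In degree $\ell$, the part with $\alpha_1=\ell$ is $H^0(P^\ell)$. This is zero, because $P$ is not torsion. By (5.3), $A$ is a subring of $R(\operatorname{gr}E)$, and it is generated in degree $\ell$. So $A_m$ lies in the part with $\alpha_1\le(1-1/\ell)m$. For large $m$ this gives
$$\dim A_m\le\sum_{\alpha_1\le(1-1/\ell)m}\deg B_\alpha<\sum_\alpha\deg B_\alpha=\dim R_m,$$
where the sums are over $|\alpha|=m$. This contradicts $\dim A_m=\dim R_m$.

Hence $\operatorname{gr}E$ is ample. Together with Section 5 and Proposition 6.1, this proves Theorem 3.3, and with it Theorems A–D. ∎
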